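\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\O{\mathcal{O}}
\def\E{\mathcal{E}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\bB{\mathbf{B}}
\def\bD{\mathbf{D}}
\def\bG{\mathbf{G}}
\def\bK{\mathbf{K}}
\def\bN{\mathbf{N}}
\def\bR{\mathbf{R}}
\def\bT{\boldsymbol{\Theta}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\eps{\varepsilon}
\def\simq{\sim_{\Q}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\title[Quotients by birational involutions]{Degree of irrationality of quotients\\ of projective space by birational involutions}
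\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 2$ we construct a birational involution of $\P^n$ whose quotient has degree of irrationality exactly $2^{n-2}$, and a real $n$-fold that is rational over $\C$ and has degree of irrationality $2^{n-1}$ over $\R$. We also show that the degree of irrationality can be exponential in the dimension for varieties with unirational parametrizations of coprime degrees. The proof extends Sarkisov's inequality from conic bundles to rationally connected fibrations.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

A quantitative form of the L\"uroth problem asks how far from rational a subfield of a purely transcendental field can be. The usual measure is the \emph{degree of irrationality} $\irr(X)$ of an $n$-dimensional variety $X$, that is, the least degree of a dominant rational map $X\dasharrow\P^n$ defined over the ground field (see~\cite{BDELU}). The first case to consider is that of subfields of index two. These correspond to quotients of $\P^n$ by birational involutions and, over non-closed fields, to varieties that become rational after a quadratic extension. It is natural to ask whether their degree of irrationality is bounded.

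The gonality of a curve cannot increase under a dominant map, but the degree of irrationality of a surface can~\cite{Yoshihara}. A smooth cubic threefold has a parametrization of degree $2$ and is not rational~\cite{ClemensGriffiths}; its degree of irrationality is $2$. It follows from~\cite{IskovskikhManin} that a general quartic threefold has degree of irrationality $3$. The first rationally connected varieties with larger values were found in~\cite{ChenStapleton}: these are very general Fano hypersurfaces of small index, for which differential forms in positive characteristic give a lower bound of order $\sqrt{n}$. They are not known to be unirational. Recently it was shown in~\cite{FiammengoLuders} that a variety with parametrizations of coprime degrees need not be retract rational. Our main result is that parametrizations of the smallest possible degrees are compatible with exponential degree of irrationality.

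\begin{theorem}\label{maintheorem}
Let $n\ge 2$.

1. There is a birational involution $\iota$ of $\P^n_{\C}$ such that $\irr(\P^n/\iota)=2^{n-2}$.

2. Let $k'/k$ be a quadratic extension of fields of characteristic zero, for instance $\C/\R$. There is a smooth projective $n$-fold $X$ over $k$ that is rational over $k'$ and has $\irr(X)=2^{n-1}$.

3. There is a smooth complex projective $n$-fold $X$ that admits dominant rational maps $\P^n\dasharrow X$ of degrees $2$ and $3$ and has $\irr(X)\ge 2^{\lfloor (n-2)/4\rfloor}$.
\end{theorem}

\begin{remark}
The varieties in statement~3 have universally trivial Chow group of zero-cycles, because the degrees of the two parametrizations are coprime. So the obstructions that come from the decomposition of the diagonal vanish for them.
\end{remark}

Our examples are towers of fibrations with large discriminants. To describe the property of the discriminants that we use, let $Z\to B$ be a fibration and let $P\subset B$ be a prime divisor. Consider a divisorial valuation $\ord_E$ of $k(Z)$ that restricts to $m_E\ord_P$ on $k(B)$, where $m_E>0$. Following~\cite{Skorobogatov}, we call $E$ \emph{split} if $m_E=1$ and $k(P)$ is algebraically closed in $k(E)$. The fibration is \emph{non-split over $P$} if no such $E$ is split. For example, a standard conic bundle is non-split over its discriminant.

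\begin{proposition}\label{proposition:genus}
For every $n$ there is a rational number $0<\delta\le 1$ with the following property. Let $\pi\colon Z\to B$ be a rationally connected fibration of smooth projective varieties with $\dim Z\le n$, non-split over every component of a smooth divisor $\Delta\subset B$. Let $C$ be a general fiber of a fibration of $Z$ into curves, and assume that $\pi(C)$ is not a point. Then
$$2g(C)-2\ge \pi^*(K_B+\delta\Delta)\cdot C.$$
\end{proposition}

\begin{remark}
The model for this statement is Sarkisov's theorem on conic bundles with effective $4K_B+\Delta$ (see~\cite{Sarkisov}, \cite{Corti}). We need arbitrary rationally connected fibers even to treat towers of conic bundles, since we apply the inequality to intermediate fields about which little is known. The number $\delta$ comes from Birkar's boundedness theorems, and we do not estimate it.
\end{remark}

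Proposition~\ref{proposition:genus} is proved by a variant of the Noether--Fano method: we take a mobile system of degree zero on $C$ and follow its thresholds of canonical adjunction down a tower of Fano fibrations. In section~\ref{section:preliminaries} we collect the results that we use. In section~\ref{section:wronskian} we construct a covariant that vanishes along non-split divisors. We apply it to a single Fano fibration in section~\ref{section:fano}, and prove Proposition~\ref{proposition:genus} by induction in section~\ref{section:rc}. Theorem~\ref{maintheorem} is deduced in section~\ref{section:towers}.

The ground field $k$ has characteristic zero. Varieties are geometrically integral, and models of function fields are normal and projective. A \emph{fibration} is a surjective morphism of such models with geometrically integral generic fiber; it is \emph{rationally connected} if its geometric generic fiber is. The boundary of a pair is an effective $\Q$-divisor.

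\section{Preliminaries on valuations and adjunction}\label{section:preliminaries}

We use the terminology of~\cite{KollarMori}. A \emph{prime divisor} of a function field is a prime divisor on one of its models, identified with its valuation. A \emph{b-divisor} $\bD$ is a formal $\Q$-linear combination of prime divisors whose trace $\bD_Y$ on every model $Y$ is a finite sum. We write $\bD=\bD^+-\bD^-$ for the decomposition into positive and negative parts. The pull-backs of a $\Q$-Cartier divisor $D$ form a b-divisor $\overline{D}$, and a rational form of top degree gives the canonical b-divisor $\bK(Y)$. If $K_Y+D$ is $\Q$-Cartier, the corresponding bold letter denotes
$$\bD=\overline{K_Y+D}-\bK(Y).$$
A pair $(Y,D)$ is $\eps$-lc if all coefficients of $\bD$ are at most $1-\eps$. We always take $0<\eps\le\frac12$.

Let $g\colon Y\to S$ be a fibration. The valuation of a prime divisor $E$ of $k(Y)$ is either trivial on $k(S)$, or restricts to $m_E\ord_P$ for a prime divisor $P$ of $k(S)$. In the second case $E$ is \emph{vertical} and lies over $P$. Put $g^*P=\sum m_EE$, where the sum is over all $E$ lying over $P$. This defines a pull-back of b-divisors, which agrees with the usual one on $\Q$-Cartier divisors. Put
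$$\bN_{Y/S}=\sum_{E\text{ vertical, not split}}m_EE.$$
This is a b-divisor, since the fibers of $g$ over a dense open set are geometrically integral.

The theorems quoted below are stated in the literature over algebraically closed fields. Their assertions can be checked after extending the ground field, so they hold over $k$. We fix an upper bound $n$ for all dimensions; \emph{bounded} means bounded in terms of $n$ and $\eps$.

\begin{theorem}[{\cite[Theorems~1.1 and~1.8]{Birkar-BAB}}]\label{theorem:BAB}
There are a positive integer $r$ and a rational number $0<\eta<1$, depending only on $n$ and $\eps$, with the following property. Let $(F,D_F)$ be a projective $\eps$-lc pair over a field of characteristic zero, with $-K_F$ ample and $K_F+D_F\simq 0$. Then $-rK_F$ is a very ample Cartier divisor of bounded degree, and $(F,D_F+\eta G)$ is klt for every effective $G\simq -K_F$.
\end{theorem}

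Next we recall the canonical bundle formula. Let $g\colon Y\to S$ be a fibration, and let $\Theta$ be a $\Q$-divisor, not necessarily effective, with $K_Y+\Theta\simq g^*L$. Assume that the generic fiber of $(Y,\Theta)$ is a crepant birational pull-back of a klt pair. Write $\bT=\sum\theta_EE$. The \emph{discriminant} $\bB=\sum b_PP$ is defined by
$$1-b_P=\inf_{E\text{ over }P}\frac{1-\theta_E}{m_E}.$$
In particular,
\begin{equation}\label{eq:discriminant}
m_Eb_P\ge\theta_E\quad\text{for every $E$ over $P$}.
\end{equation}

\begin{theorem}\label{theorem:cbf}
1 \textup{(\cite{Kawamata}, \cite[Theorem~0.2]{Ambro})}. There is a nef $\Q$-divisor $M$ on a resolution of $S$ such that $\overline{L}=\bK(S)+\bB+\overline{M}$.

2 \textup{(\cite[Theorem~1.1]{Birkar-fibrations})}. If $(Y,\Theta)$ is an $\eps$-lc pair and $-K_Y$ is big over $S$, then all $b_P\le 1-2\eps'$, where $\eps'>0$ depends only on $n$ and $\eps$.
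\end{theorem}

\begin{corollary}\label{corollary:descent}
Assume that $\Theta$ is effective, and let $A$ be an ample $\Q$-divisor on $S$. There is a pair $(S,\Theta')$ with $K_S+\Theta'\simq L+A$ such that $g^*\bT'\ge\bT$ along all vertical prime divisors. Under the assumptions of Theorem~\ref{theorem:cbf}(2) this pair can be chosen $\eps'$-lc.
\end{corollary}
\begin{proof}
Let $S'$ be the resolution in Theorem~\ref{theorem:cbf}(1). The divisor $M+A|_{S'}$ is nef and big; choose an effective $M'\simq M+A|_{S'}$, and let $\Theta'$ be the push-forward of $\bB_{S'}+M'$. Then $\bT'=\bB+\overline{M'}\ge\bB$. Inequality~\eqref{eq:discriminant} shows both that $\Theta'$ is effective and that $g^*\bT'\ge\bT$ along vertical divisors. For the last assertion take for $M'$ the sum of a sufficiently small multiple of a fixed effective divisor and a general ample $\Q$-divisor.
\end{proof}

We need Viehweg's weak positivity with a fractional twist from the base.

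\begin{theorem}\label{theorem:wp}
Let $g\colon W\to S$ be a fibration of smooth varieties. Let $T$ be a simple normal crossing $\Q$-divisor on $W$ with coefficients in $[0,1]$, let $L$ be a Cartier divisor on $W$, and let $Q$ be a $\Q$-divisor on $S$. Assume that
$$L+g^*Q\simq q(K_{W/S}+T)$$
for a positive integer $q$. Let $\E$ be a direct sum of copies of $g_*\O_W(L)$, and let $A$ be an ample $\Q$-divisor on $S$. Then for sufficiently divisible $j$ the sheaf $(\Sym^j\E)^{\vee\vee}\otimes\O_S(jQ+jA)$ is generated by global sections at the generic point.
\end{theorem}
\begin{proof}
If $Q$ is Cartier, then $g_*\O_W(L)\otimes\O_S(Q)$ is weakly positive by~\cite[Theorem~D]{DuttaMurayama}. So is a direct sum of its copies~\cite[\S2.3]{Viehweg}, and this is our assertion. In general take a Bloch--Gieseker cover $\tau\colon\tilde S\to S$ on which $Q$ becomes $\Q$-linearly equivalent to a Cartier divisor~\cite[Theorem~4.1.10]{Lazarsfeld}. With a general choice of the branch divisors, $W\times_S\tilde S$ is smooth and $T$ pulls back to a simple normal crossing divisor with the same coefficients. By flat base change the assertion holds after pulling back by $\tau$, with $A/2$ in place of $A$. Now push forward and apply the trace $\tau_*\O_{\tilde S}\to\O_S$, using that $\tau_*\O_{\tilde S}\otimes\O_S(jA/2)$ is globally generated.
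\end{proof}

Finally, we use the Minimal Model Program in the following form.

\begin{lemma}\label{lemma:mmp}
Let $(Y,D)$ be an $\eps$-lc pair with a fibration $Y\to B$. Assume that $D$ is $\Q$-Cartier and big over $B$, and that $K_Y+D$ is pseudo-effective over $B$ while $K_Y$ is not. Let $t\in(0,1]$ be the least number such that $K_Y+tD$ is pseudo-effective over $B$. Then $t$ is rational, and there are a birational contraction $\chi\colon Y\dasharrow Y'$ and a fibration $g\colon Y'\to S$, both over $B$, such that for $D'=t\chi_*D$ the following holds.

1. $\dim S<\dim Y$, and $-K_{Y'}$ is ample over $S$.

2. $K_{Y'}+D'\simq g^*L$, where $L$ is ample over $B$.

3. $\bD'\le\bD$; in particular, $(Y',D')$ is $\eps$-lc.
\end{lemma}
\begin{proof}
By~\cite[Corollary~1.1.5]{BCHM} the number $t$ is rational, and the ample model $Y'$ of $K_Y+t'D$ over $B$ is the same for all $t'>t$ close to $t$. Hence $K_{Y'}$ and $\chi_*D$ are $\Q$-Cartier. Letting $t'$ tend to $t$, we get statement~3 and see that $K_{Y'}+D'$ is nef over $B$. By the base point free theorem it is semiample over $B$. It is not big over $B$, so it defines the required fibration $g$. Ample models are unique, so $Y'$ and $S$ are defined over $k$.
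\end{proof}

\section{Detecting non-split divisors}\label{section:wronskian}

Let $S$ be a smooth variety, $K=k(S)$, and let $F$ be a normal projective variety of dimension $d\ge1$ over $K$. Assume that $-rK_F$ is very ample of degree $\nu$, and put $V=H^0(F,-rK_F)$.

Let $E$ be a prime divisor of $K(F)$ lying over a prime divisor $P\subset S$. For a rational $d$-form $\omega$ on $F$ put $\ord_E\omega=\ord_E(\omega\wedge\omega_S)$, where $\omega_S$ generates the canonical sheaf of $S$ at the generic point of $P$. This extends to all tensor powers; it is the order along $E$ in the corresponding power of the relative canonical sheaf. A top degree product of logarithmic differentials has at most a simple pole along $E$. Therefore
\begin{equation}\label{eq:forms}
\ord_E(df_1\wedge\ldots\wedge df_d)\ge\sum\ord_Ef_i+m_E-1.
\end{equation}
The same inequality holds for a prime divisor $E\subset F$ if we put $m_E=0$. In both cases the left hand side is non-negative when all $f_i$ are regular along $E$.

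\begin{lemma}\label{lemma:covariant}
There are positive integers $l$ and $r'$, bounded in terms of $d$, $r$ and $\nu$, and a non-zero homogeneous polynomial map
$$\Phi\colon V^{d+2}\to H^0(F,-r'K_F)$$
of degree $l$ over $K$ with the following property. Let $E$ lie over a prime divisor $P\subset S$, and let $s=(s_0,\ldots,s_{d+1})$ satisfy $\ord_Es_i\ge 0$ for all $i$. Then $\ord_E\Phi(s)\ge0$, and $\ord_E\Phi(s)\ge m_E$ if $E$ is not split.
\end{lemma}
\begin{proof}
\emph{Step 1: construction.} Put
$$y_i=s_i/s_0,\qquad \omega=dy_1\wedge\ldots\wedge dy_d,\qquad J=s_0^{d+1}\omega.$$
When $s_0J\neq0$, let $\partial_1,\ldots,\partial_d$ be the $K$-derivations of $K(F)$ dual to $dy_1,\ldots,dy_d$. Let $\mu_1,\ldots,\mu_\rho$ be all monomials of degree at most $\nu-1$ in $y_1,\ldots,y_{d+1}$. A general $s$ maps $F$ birationally onto a hypersurface of degree $\nu$, so that these monomials are linearly independent over $K$. By the classical Wronskian criterion there are multi-indices $\alpha_1,\ldots,\alpha_\rho$ with $|\alpha_i|<\rho$ such that
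$$w=\det(\partial^{\alpha_i}\mu_j)\neq0.$$
(The span of the derivatives of order at most $i$ of the vector $(\mu_j)$ grows with $i$ until it is stable under all derivations. It is then defined over $K$, and so is the whole space.) We fix these multi-indices and let $s$ vary.

Trivialize the canonical sheaf by means of a fixed transcendence basis of $K(F)$ over $K$. By the chain rule, $w$ is a universal polynomial in the $s_i$, their partial derivatives, $s_0^{-1}$ and $J^{-1}$. It does not change if $s$ is multiplied by an element of $K^*$. So there are integers $a\ge\rho\nu$ and $b\ge2\rho^2+2$, depending only on $d$ and $\nu$, such that
$$\Phi(s)=s_0^aJ^bw$$
is a homogeneous polynomial in $s$ of degree $l=a+(d+1)b$. Its values are rational sections of $-r'K_F$, where $r'=rl-b$.

\emph{Step 2: poles.} Let $E$ be either a prime divisor on $F$, or a divisor as in the lemma, and let all $\ord_Es_i\ge 0$. In estimating $\ord_E\Phi(s)$ we may assume that $s_0J\neq 0$, by interpolating at rational points of a line through $s$. Put $p=\ord_Es_0$ and $z=\ord_EJ$. Then $\ord_Ey_i\ge-p$, and~\eqref{eq:forms} with the remark following it gives
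$$z\ge 0,\qquad z\ge m_E-1.$$
The function $\partial_if$ is the ratio to $\omega$ of the form obtained from $\omega$ by replacing $dy_i$ with $df$. Hence
$$\ord_E\partial_if\ge\ord_Ef-(d-1)p-1-\ord_E\omega=\ord_Ef+2p-1-z.$$
Suppose that $(p,z)\neq(0,0)$. Then every $\partial_i$ lowers the order by at most $2z$. Thus $\ord_Ew\ge-\rho(\nu-1)p-2\rho^2z$, and
$$\ord_E\Phi(s)\ge p+2z\ge\max(1,2m_E-2)\ge m_E.$$
If $p=z=0$, then $m_E\le1$, the derivations $\partial_i$ preserve the valuation ring $\O_E$, and $\ord_E\Phi(s)=\ord_Ew\ge0$. In particular, $\Phi(s)$ is always regular on $F$.

\emph{Step 3: splitting.} It remains to show that if $E$ lies over $P$, $p=z=0$, and $w$ is a unit of $\O_E$, then $E$ is split. We know that $m_E=1$, so a uniformizer $\varpi$ of $\O_P$ is a uniformizer of $\O_E$. The $\partial_i$ induce derivations of $k(E)$ that vanish on the algebraic closure $\kappa$ of $k(P)$ in $k(E)$. The residues $\bar y_1,\ldots,\bar y_d$ are algebraically independent over $k(P)$, since these derivations are dual to them. The residues $\bar\mu_j$ are linearly independent over $\kappa$, since $w$ is a unit.

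As $w\neq 0$, the image of $F$ under $s$ is a hypersurface of degree at least $\nu$. Hence its degree is $\nu$, and it is birational to $F$. Let $G\in\O_P[Y_1,\ldots,Y_{d+1}]$ be its primitive equation. The reduction $\bar G$ vanishes at $\bar y$, while no non-zero polynomial over $\kappa$ of degree less than $\nu$ does. So $\bar G$ is irreducible over $\kappa$. Therefore $\varpi$ generates a prime ideal of $\O_P[Y]/(G)$, and this ideal is the center of $E$. The localization at it is a discrete valuation ring, and so coincides with $\O_E$. Thus $k(E)$ is the field of fractions of $k(P)[Y]/(\bar G)$, and $k(E)\otimes_{k(P)}\kappa$ is a domain. It contains $\kappa\otimes_{k(P)}\kappa$, which forces $\kappa=k(P)$.
\end{proof}

\section{Bounding non-split divisors: Fano fibrations}\label{section:fano}

Let $S$ be a smooth projective variety, and let $(F,D_F)$ be a pair of dimension $d\ge 1$ over $K=k(S)$ as in Theorem~\ref{theorem:BAB}. Let $g\colon W\to S$ be a fibration with $W$ smooth, and let $\mu\colon W_K\to F$ be a birational morphism from its generic fiber. Let $D_W$ be a $\Q$-divisor on $W$ that restricts on $W_K$ to the crepant pull-back of $D_F$, and such that
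$$K_{W/S}+D_W\simq g^*\Lambda$$
for a $\Q$-divisor $\Lambda$ on $S$.

\begin{lemma}\label{lemma:fano}
Suppose that for every prime divisor $P\subset S$ we are given a prime divisor $E_P\subset W$ that dominates $P$ and has coefficient zero in $D_W$. Let $\Sigma$ be the sum of those $P$ for which $E_P$ is not split. Then $\lambda\Lambda-\Sigma$ is pseudo-effective, where $\lambda$ is a positive integer depending only on $n$ and $\eps$.
\end{lemma}
\begin{proof}
Note first that $\Lambda$ is pseudo-effective, by Theorem~\ref{theorem:cbf}(1) and~\eqref{eq:discriminant}. So it is enough to prove the assertion for some bounded positive $\lambda$.

Take $r$ and $\eta$ from Theorem~\ref{theorem:BAB}, and put $q=\lceil r/\eta\rceil$. The pair $(F,(1+\frac rq)D_F)$ is klt. Let $T_0$ be the closure in $W$ of the crepant pull-back of its boundary. Blowing up $W$ and pulling $D_W$ back crepantly, we may assume that the union of the supports of $D_W$ and $T_0$ has simple normal crossings. Put
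$$U=qT_0^+-(q+r)D_W,\qquad L=-rK_{W/S}+\lceil U\rceil,\qquad T=T_0^++\tfrac1q(\lceil U\rceil-U).$$
Then
$$L+(q+r)g^*\Lambda\simq q(K_{W/S}+T).$$
On the generic fiber we have
$$U=r(K_{W_K}-\mu^*K_F)+qT_0^-.$$
The first summand is integral, and the second is effective and $\mu$-exceptional. So no rounding takes place along $T_0^+$, and the coefficients of $T$ lie in $[0,1)$. Also, the generic stalk of $g_*\O_W(L)$ is $V=H^0(F,-rK_F)$. Since $U$ has coefficient zero at $E_P$, every element $s$ of the stalk of $g_*\O_W(L)$ at the generic point of $P$ has $\ord_{E_P}s\ge0$.

Let $\E=g_*\O_W(L)^{\oplus(d+2)}$, and take $\Phi$, $l$, $r'$ from Lemma~\ref{lemma:covariant}. The polynomial $\Phi^j$ defines a non-zero linear map
$$\Sym^{lj}(V^{d+2})\to H^0(F,-r'jK_F).$$
In characteristic zero a symmetric power is spanned by powers of elements. So this map sends the stalk of $\Sym^{lj}\E$ at $P$ to sections whose order along $E_P$ is non-negative, and is at least $jm_{E_P}$ if $P\subset\Sigma$. Let $A$ be an ample $\Q$-divisor on $S$, and put
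$$\Xi=\Sigma-l(q+r)\Lambda-lA=\sum\xi_PP.$$
By Theorem~\ref{theorem:wp}, for some $j$ we obtain a non-zero $\sigma\in H^0(F,-r'jK_F)$ with
$$\ord_{E_P}\sigma\ge j\,m_{E_P}\xi_P\quad\text{for all $P$}.$$

Regard $\sigma$ as a rational section of $-r'jK_{W/S}$, and put
$$\Theta=(1-\eta)D_W+\frac{\eta}{r'j}\operatorname{div}\sigma.$$
Then $K_{W/S}+\Theta\simq(1-\eta)g^*\Lambda$. By the choice of $\eta$, the generic fiber of $(W,\Theta)$ is the crepant pull-back of a klt pair on $F$. By~\eqref{eq:discriminant} the trace on $S$ of the discriminant of $\Theta$ is at least $\frac{\eta}{r'}\Xi$. Hence $(1-\eta)\Lambda-\frac{\eta}{r'}\Xi$ is pseudo-effective by Theorem~\ref{theorem:cbf}(1). Letting $A$ tend to zero, we find that
$$\Big(\frac{r'(1-\eta)}{\eta}+l(q+r)\Big)\Lambda-\Sigma$$
is pseudo-effective. The coefficient of $\Lambda$ is bounded.
\end{proof}

\section{Bounding non-split divisors: rationally connected fibrations}\label{section:rc}

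In this section we prove Proposition~\ref{proposition:genus}, and we keep its notation.

The curve $C$ defines a degree on b-divisors. For a prime divisor $E$ of $k(Z)$ put $\deg E=E\cdot C\ge0$ if $E$ is a divisor on $Z$, and $\deg E=0$ otherwise. This does not change if $Z$ is replaced by a higher model, since a general $C$ avoids any given subset of codimension two. For a prime divisor $P$ of a subfield put
$$\deg P=\sum_{E\text{ over }P}m_E\deg E.$$
Call a model of the subfield \emph{clean} if all prime divisors of positive degree are divisors on it. Every model is dominated by a smooth clean one, because only finitely many prime divisors of $Z$ lie over valuations exceptional for the given model. So $\deg$ extends linearly to b-divisors. It depends only on the trace on a clean model, is preserved by pull-backs, and vanishes on principal divisors. We abbreviate $\deg\overline D$ to $\deg D$.

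Fix a smooth clean model $B'$ dominating $B$, and put $\beta=\deg\bK(B)$. We write $\bD^v$ for the part of $\bD$ that is vertical over $B'$. Call a pair $(Y,D)$ \emph{$\eps$-admissible} if
\begin{itemize}
\item $k(B)\subset k(Y)\subset k(Z)$, and $k(Y)$ is algebraically closed in $k(Z)$;
\item $Y\to B'$ is a rationally connected fibration;
\item $(Y,D)$ is $\eps$-lc, and $K_Y+D$ is pseudo-effective over $B'$.
\end{itemize}
For such a pair put
$$h=h(Y,D)=\deg(\bK(Y)+\bD^+)-\beta=\deg(K_Y+D)-\beta+\deg\bD^-.$$
We are interested in the last of the following three statements; the other two are needed for the induction.

\begin{lemma}\label{lemma:induction}
There is a number $c\ge1$, depending only on $n$ and $\eps$, such that for every $\eps$-admissible pair $(Y,D)$ the following holds.

1. $\deg\bD^-\le h$ \textup{(}equivalently, $\deg(K_Y+D)\ge\beta$\textup{)}, and $\deg(\bD^+)^v\le h$.

2. $\deg(\bG^+)^v\le c\,(h+\deg\bG^-)$ for every effective $G\simq D$.

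3. $\deg\bN_{Y/B'}\le ch$.
\end{lemma}
\begin{proof}
We use induction on $\dim Y-\dim B$, for all $\eps$ at once. If $Y\to B'$ is birational, then $Y$ is clean. Thus $\deg\bD^-=0$ and $h=\deg\bD^+=\deg\bG$, while $\bN_{Y/B'}=0$; all three statements follow.

Let $\dim Y>\dim B$. Take $\eps'$ from Theorem~\ref{theorem:cbf}(2), and let $c'$ be the constant for $\eps'$-admissible pairs of smaller dimension. Adding a small general ample $\Q$-divisor to both $D$ and $G$ changes all the degrees involved arbitrarily little, so we may assume that this has been done.

\emph{Step 1: passing to a Fano fibration.} Take a log resolution $\tilde Y\to Y$ with the boundary $\bD^+_{\tilde Y}$. This boundary is big, as it contains the pull-back of the general ample part of $D$. The divisor $K_{\tilde Y}$ is not pseudo-effective over $B'$, since the fibers are rationally connected. Lemma~\ref{lemma:mmp} gives an $\eps$-admissible pair $(Y',D')$ and a fibration $g\colon Y'\to S$ with $K_{Y'}+D'\simq g^*L$. The trace of $\bD-\bD'$ on $Y$ is effective, and $K_{Y'}+D'$ is nef over $B'$. By the negativity lemma $\bD'\le\bD$. Put $h'=h(Y',D')$; then
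$$h-h'=\deg(\bD^+-\bD'^+)\ge0.$$
For an ample $\Q$-divisor $A$ on $S$, Corollary~\ref{corollary:descent} gives an $\eps'$-admissible pair $(S,D'')$ with $K_S+D''\simq L+A$, such that $g^*\bD''\ge\bD'$ along divisors vertical over $S$. Hence
\begin{equation}\label{eq:step}
\deg\bD''^-\le\deg\bD'^-,\qquad h(S,D'')\le h'+\deg A.
\end{equation}
The divisor $A$ can be taken arbitrarily small.

\emph{Step 2: statement 1.} By induction,
$$\deg(K_Y+D)\ge\deg L=\deg(K_S+D'')-\deg A\ge\beta-\deg A.$$
Similarly,
$$\deg(\bD^+)^v\le\deg(\bD'^+)^v+h-h'\le\deg(\bD''^+)^v+h-h'\le h+\deg A.$$
Let $A$ tend to zero. This proves statement~1 for all admissible pairs of the given dimension. In particular, $\deg\bD'^-\le h'\le h$.

\emph{Step 3: statement 3.} Let $S'\to S$ be a clean resolution, and let $W$ be a smooth clean model of $k(Y)$ with morphisms to $Y'$ and $S'$. We denote the latter by $g$ as well. With $\Lambda_0=L|_{S'}-K_{S'}$ we have $K_{W/S'}+\bD'_W\simq g^*\Lambda_0$. Write $\bD'=\sum d_EE$, and put $d_E^-=\max(0,-d_E)$. Take $\lambda$ from Lemma~\ref{lemma:fano}, and put $\theta=\frac1{2\lambda}$.

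For a prime divisor $P\subset S'$ consider the prime divisors $E\subset W$ that dominate it. Let $\gamma_P$ be the minimum of $d_E^-/m_E$ over these $E$, and put $\Gamma=\sum\gamma_PP$. Since $D'$ is effective, $\Gamma$ is exceptional over $S$. Moreover,
$$\deg\Gamma\le\deg\bD'^-\le h.$$
Let $\Sigma$ be the sum of those $P$ for which one of these $E$ is not split and has $d_E^-\le\theta m_E$. Choose $E_P$ to be such a divisor if $P\subset\Sigma$, and a divisor computing $\gamma_P$ otherwise. Then
$$\Psi=-\sum_P\frac{d_{E_P}}{m_{E_P}}P\le\Gamma+\theta\Sigma.$$
Apply Lemma~\ref{lemma:fano} to $D_W=\bD'_W+g^*\Psi$. It shows that $\Lambda_0+\Psi-2\theta\Sigma$ is pseudo-effective, and hence so is $\Lambda_0+\Gamma-\theta\Sigma$. Therefore there is a $\Q$-divisor
$$G_1\simq\Lambda_0+A|_{S'}\quad\text{with}\quad G_1\ge\theta\Sigma-\Gamma.$$
Its push-forward $G''$ to $S$ is effective, $G''\simq D''$, and $G_1$ is the trace of $\bG''$ on $S'$. Statement~2 for $(S,D'')$ and~\eqref{eq:step} give
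$$\theta\deg\Sigma^v\le\deg(\bG''^+)^v+\deg\Gamma\le c'(2h+\deg A)+h.$$
A prime divisor $E$ of positive degree that is vertical over $S$ lies on $W$ and dominates a prime divisor of $S'$. If it is not split, then either it lies over $\Sigma$, or $m_E<d_E^-/\theta$. Thus
$$\deg(\bN_{Y'/S})^v\le\deg\Sigma^v+h/\theta.$$

Finally,
$$\bN_{Y/B'}\le g^*\bN_{S/B'}+(\bN_{Y'/S})^v.$$
Indeed, let $E$ be vertical and not split over $B'$, and let it lie over the prime divisor $P$ of $k(S)$. If $P$ is not split over $B'$, then $E$ appears in the first summand with the right coefficient, because multiplicities multiply. If $P$ is split over $B'$, then $E$ is not split over $S$, and has the same multiplicity over $S$ as over $B'$. By induction $\deg\bN_{S/B'}\le c'(h+\deg A)$. Letting $A$ tend to zero, we get
$$\deg\bN_{Y/B'}\le\big(c'+4\lambda(c'+1)\big)h.$$

\emph{Step 4: statement 2.} Here we must keep $G$ effective, so we do not pass to a resolution. Replace $Y$ by the relative Proj of the algebra $\bigoplus_j\O_Y(\lfloor jD\rfloor)$, which is finitely generated by~\cite{BCHM}. This is a small modification, and it makes $D$ and $G$ $\Q$-Cartier.

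Suppose that $K_Y+\frac12D$ is pseudo-effective over $B'$. Statement~1 for $(Y,\frac12D)$ gives $\deg G=\deg D\le2h$. Since $\bG=\bD+\overline G-\overline D\le\bD+\overline G$, we get $\deg(\bG^+)^v\le3h$.

Otherwise apply Lemma~\ref{lemma:mmp} to $(Y,D)$ itself; the threshold $t$ exceeds $\frac12$. We now use the letters $Y'$, $D'$, $S$, $D''$ for the result of this construction; inequalities~\eqref{eq:step} and $h'\le h$ hold as before. Put
$$\Theta=(1-\eta)D'+\eta t\chi_*G.$$
This divisor is effective and $\Q$-linearly equivalent to $D'$. By Theorem~\ref{theorem:BAB} the pair $(Y',\Theta)$ is klt over the generic point of $S$. As $\bG-\bD$ is a rational multiple of a principal b-divisor,
$$\bT=\bD'+\eta t(\bG-\bD)\ge\eta t\bG-\bR,\qquad\text{where }\bR=\bD^-+(\bD-\bD')\ge0.$$
By statement~1 for $(Y',D')$ we have
$$\deg\bR=h-\big(\deg(K_{Y'}+D')-\beta\big)\le h.$$
Corollary~\ref{corollary:descent} applied to $\Theta$ gives an effective $G''\simq D''$ on $S$ with $g^*\bG''\ge\eta t\bG-\bR$ along divisors vertical over $S$. Hence $\deg\bG''^-\le\deg\bG^-+h$, and by induction
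$$\frac\eta2\deg(\bG^+)^v\le\deg(\bG''^+)^v+h\le c'(2h+\deg A+\deg\bG^-)+h.$$
Letting $A$ tend to zero completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:genus}]
We may assume that $Z$ maps to $B'$. Let $\psi$ be the fibration with fiber $C$. As $\pi(C)$ is not a point, $\psi$ is generically finite on a general fiber of $\pi$. Let $2D$ be the pull-back under $\psi$ of a general sufficiently ample divisor. Then $(Z,D)$ is $\frac12$-admissible, and $D\cdot C=0$, so that
$$h(Z,D)=2g(C)-2-\beta.$$
Let $\boldsymbol\Delta$ be the b-divisor that consists of the components of $\Delta$ only. By assumption $\pi^*\boldsymbol\Delta\le\bN_{Z/B'}$. Take $c$ from Lemma~\ref{lemma:induction} for $\eps=\frac12$, and a rational number $0<\delta\le1/c$. Then
$$2g(C)-2\ge\deg\big(\bK(B)+\delta\boldsymbol\Delta\big).$$
Since $B$ and $\Delta$ are smooth, the pair $(B,\delta\Delta)$ is canonical. This means that $\bK(B)+\delta\boldsymbol\Delta\ge\overline{K_B+\delta\Delta}$, and the assertion follows.
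\end{proof}

\section{Towers of fibrations}\label{section:towers}

Now we prove Theorem~\ref{maintheorem}. The link between Proposition~\ref{proposition:genus} and the degree of irrationality is the Castelnuovo--Severi inequality: a curve whose function field is generated by two functions of degrees $e_1$ and $e_2$ has genus at most $(e_1-1)(e_2-1)$.

\begin{lemma}\label{lemma:tower}
Let $X=X_m\to X_{m-1}\to\ldots\to X_0$ be fibrations of smooth projective varieties of positive dimension, such that all $X\to X_i$ are rationally connected. Let $n=\dim X\ge2$, and take $\delta$ from Proposition~\ref{proposition:genus}. Suppose that for every $i<m$ there are a very ample divisor $H_i$ and a smooth divisor $\Delta_i$ on $X_i$ such that $X_{i+1}\to X_i$ is non-split over all components of $\Delta_i$, and
\begin{equation}\label{eq:large}
K_{X_i}+\delta\Delta_i-2^{m+1}H_i\quad\text{is ample}.
\end{equation}
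Then $\irr(X)\ge2^m$.
\end{lemma}
\begin{proof}
Assume that $k(X)$ contains the field $k(\P^n)$ with index less than $2^m$. Consider the composita $M_i=k(\P^n)\cdot k(X_i)$. They form a chain
$$k(\P^n)\subset M_0\subset M_1\subset\ldots\subset M_m=k(X),$$
so $M_i=M_{i+1}$ for some $i$. Let $Z$ be a smooth model of this field with morphisms $\varphi\colon Z\to\P^n$ and $\pi\colon Z\to X_i$, and let $e=\deg\varphi<2^m$. The generic fiber of $\pi$ is dominated by that of $X\to X_i$, so $\pi$ is a rationally connected fibration. It is non-split over the components of $\Delta_i$, because a split divisor of $k(Z)$ would restrict to a split divisor of the subfield $k(X_{i+1})$.

The field $k(Z)$ is generated over $k(\P^n)$ by $k(X_i)$. By the primitive element theorem it is generated by a single non-constant ratio $u$ of two sections of $H_i$. By Bertini's theorem the preimage under $\varphi$ of a general line $\ell\subset\P^n$ is a geometrically irreducible curve $C$. The function $u$ is not constant on $C$, and generates $k(C)$ over $k(\ell)$. After blowing up $Z$, the preimages of the lines through a general point of $\P^n$ become the fibers of a fibration. The Castelnuovo--Severi inequality and Proposition~\ref{proposition:genus} now give
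$$2e\,\pi^*H_i\cdot C>2g(C)-2\ge\pi^*(K_{X_i}+\delta\Delta_i)\cdot C\ge2^{m+1}\pi^*H_i\cdot C,$$
which is impossible.
\end{proof}

We use two kinds of steps to build the towers. In both examples $B$ is a smooth projective variety, $P\subset B$ is a prime divisor, and $f\in k(B)$ has $\ord_Pf=1$.

\begin{example}\label{example:conic}
Let $a\in k(B)$ be a unit along $P$ whose residue is not a square in $k(P)$. Consider a fibration over $B$ with generic fiber birational to the conic
$$x^2-ay^2=f.$$
If $E$ were a split divisor over $P$, then $a$ would not be a square in $k(E)$. The left hand side would have even order along $E$, while $\ord_Ef=1$. So the fibration is non-split over $P$. The conic is rational over $k(B)(\sqrt a)$.
\end{example}

The next example is modelled on varieties over local fields that have points of coprime degrees but no rational points (cf.~\cite{ColliotTheleneCoray}).

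\begin{example}\label{example:coprime}
Let $k=\C$, let $a$ be as above, and let $b$ be a unit along $P$ whose residue is not a cube. Let $N_b(w_0,w_1,w_2)$ be the norm form of $\C(B)(\sqrt[3]b)$ over $\C(B)$. Consider a fibration with generic fiber birational to the fourfold
$$x^2-ay^2=fu,\qquad N_b(w_0,w_1,w_2)=f\,\frac{u-1}{u-2}.$$
Assume that $E$ is a split divisor over $P$. By the first equation $\ord_Eu$ is odd, so $(u-1)/(u-2)$ is a unit along $E$. Then $\ord_EN_b(w)=1$. But $b$ is not a cube in $k(E)$, so this order is divisible by $3$. Hence the fibration is non-split over $P$.

Over $\C(B)(\sqrt a)$ the fourfold is rational, with coordinates $w_0$, $w_1$, $w_2$ and $x+\sqrt a\,y$. Over $\C(B)(\sqrt[3]b)$ the form $N_b$ is a product of three independent linear forms. The fourfold is again rational: two of these forms together with $x$ and $y$ are coordinates.
\end{example}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
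In each case $n$, and hence $\delta$, is fixed in advance, as is the length $m$ of the tower. We construct the varieties $X_i$ one after another. Given $X_i$, choose a very ample $H_i$, a general divisor $\Delta_i\in|jH_i|$ with $j$ so large that~\eqref{eq:large} holds, and a function $f_i$ with a simple zero along each component of $\Delta_i$. Then define $X_{i+1}\to X_i$ by one of the two examples, with $f=f_i$.

1. Let $m=n-2$, let $X_0=\P^2$ with affine coordinates $a$ and $b$, and use Example~\ref{example:conic} with this $a$ at every step. Since $\C(X_0)$ is algebraically closed in $\C(X_i)$, the function $a$ is not a square on $X_i$. By Bertini's theorem the preimage of $\Delta_i$ in the corresponding double cover is irreducible, so $a$ is not a square on $\Delta_i$ either. The geometric generic fibers of $X\to X_i$ are rational. Lemma~\ref{lemma:tower} gives $\irr(X)\ge2^m$.

On the other hand, the equations $x_i^2=ay_i^2+f_i$ show that $\C(X)$ has degree at most $2^m$ over $\C(a,b,y_0,\ldots,y_{m-1})$. So $\irr(X)=2^m$. The field $\C(X)(\sqrt a)$ is purely transcendental over $\C(\sqrt a,b)$, and hence over $\C$. Its non-trivial automorphism over $\C(X)$ is the required involution $\iota$.

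2. Let $k'=k(\sqrt a)$, $m=n-1$ and $X_0=\P^1$, and use Example~\ref{example:conic} with this constant $a$. For $\Delta_0$ take a large set of $k$-points. For $i>0$ the divisor $\Delta_i$ is geometrically irreducible. So $a$ is not a square on any component of any $\Delta_i$. As before, $\irr(X)=2^m$, and $X$ is rational over $k'$.

3. Let $m=\lfloor(n-2)/4\rfloor$, let $X_0=\P^{n-4m}$, and let $a$ and $b$ be two of the affine coordinates on $X_0$. Use Example~\ref{example:coprime} at every step. Bertini's theorem shows as in case~1 that $a$ is not a square and $b$ is not a cube on $\Delta_i$. Thus $\irr(X)\ge2^m$ by Lemma~\ref{lemma:tower}. The fields $\C(X)(\sqrt a)$ and $\C(X)(\sqrt[3]b)$ are purely transcendental over $\C$, and give the parametrizations of degrees $2$ and $3$.
\end{proof}

\end{document}
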